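\documentclass[12pt,leqno]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\makeatletter
\@addtoreset{equation}{section}
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\qed}{\hfill{\rule{7pt}{7pt}}\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{The Euler characteristic as a height\\ for $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every variety is covered by open subsets on which the Euler
characteristic of a perverse sheaf bounds linearly its rank, its Betti
numbers, its singularities and its wild ramification. The open subsets
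do not depend on the sheaf. We deduce a Hermite-Minkowski theorem in
arbitrary dimension, with the Euler characteristic in place of the
discriminant, and a converse to Deligne's theorem on tamely ramified
sheaves.
\end{abstract}

Let $k$ be an algebraically closed field, $U$ a smooth connected affine
scheme of dimension $d$ over $k$ and ${\cal F}$ a smooth $\ell$-adic
sheaf on $U$. Kato and Saito \cite{KS} attach to ${\cal F}$ a 0-cycle
class ${\rm Sw}({\cal F})$ on the boundary and prove
\begin{equation}
\chi_c(U,{\cal F})={\rm rank}\,{\cal F}\cdot\chi_c(U)
-\deg{\rm Sw}({\cal F}).
\label{eqgos}
\end{equation}
For a curve, this formula can be read in two directions. It computes
the Euler characteristic from the ramification. Conversely, if
$\chi_c(U)<0$, the integer $\chi_c(U,{\cal F})$ bounds the rank and all
the local conductors. For $d\ge2$, the second reading breaks down, even
on a product of hyperbolic curves (Remark \ref{rmkex}). Our purpose is
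to restore it in every dimension, on open subsets chosen independently
of the sheaf.

Let $S\subset k$ be a finite set with $s>(N+1)^2$ elements. Let
$\Omega_S\subset\PP^N$ be the complement of the hyperplanes with
coefficients in $S$ and put
\begin{equation}
\e=\frac N{s-(N+1)^2}.
\label{eqeps}
\end{equation}
For $S={\mathbb F}_q$, the scheme $\Omega_S$ is Drinfeld's half space
over the finite field. Every point of every variety has an affine open
neighborhood that is a subscheme of some $\Omega_S$, with $\e$ as small
as we like (Lemma \ref{lmsmall}). We prove in Theorem \ref{thmiso} that,
for every affine subscheme $U\subset\Omega_S$, every perverse sheaf $P$
on $U$ and a general hyperplane $H$, we have
\begin{equation}
0\le\chi_c(U\cap H,P[-1])\le\e\cdot\chi_c(U,P).
\label{eqiso}
\end{equation}
There is no condition on the support, the rank or the ramification of
$P$, and no resolution of singularities is assumed. For
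$S={\mathbb F}_q$, the order of magnitude $1/q$ of $\e$ is optimal.

We regard (\ref{eqiso}) as a linear isoperimetric inequality. It implies
\begin{equation}
\dim H^i_c(U,P)\le(1+\e)\,\e^i\,\chi_c(U,P)
\label{eqbetti}
\end{equation}
for $i\ge0$. Thus, for small $\e$, almost all the cohomology of every
perverse sheaf lies in the middle degree. If $\e<1$, it also implies
\begin{equation}
\chi_c(U,P)\le c(P)\le\frac{1+\e}{1-\e}\,\chi_c(U,P),
\label{eqcomp}
\end{equation}
where $c(P)$ is the complexity of Sawin \cite{QST} (Theorem
\ref{thmbetti}). For a smooth sheaf, the rank and the degree of the Swan
class therefore bound the ramification in codimension 1 (Corollary
\ref{corram}).

We give two applications. The first is a Hermite-Minkowski theorem.
Every variety over a finite field has a dense open subscheme $U$ with
the following properties (Theorems \ref{thmN} and \ref{thmH}). Up to
twist, only finitely many simple perverse sheaves on $U$ have Euler
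characteristic below a given bound. Only finitely many smooth connected
affine varieties $V$, quasi-finite and generically unramified over $U$,
have $|\chi_c(V)|$ below a given bound. Neither the degree nor the branch
locus is fixed. The second application concerns Deligne's theorem
\cite{Il} that $\chi_c(U,{\cal F})={\rm rank}\,{\cal F}\cdot\chi_c(U)$ for
a tamely ramified sheaf. On the complement of a divisor with simple normal
crossings and for sheaves of bounded rank, we show that this equality on
finitely many fixed open subsets forces tameness (Theorem \ref{thmtame}).

Earlier work mostly starts from a bound on the ramification. Deligne's
finiteness theorem \cite{EK} and the Hermite-Minkowski theorems of
Hiranouchi \cite{Hi} and of Hu and Teyssier \cite{HT} assume such a bound.
The finiteness theorem in \cite{QST} assumes a bound on the Betti numbers
of general linear sections of all dimensions. Our contribution to
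these statements is that one Euler characteristic suffices.
The non-negativity in (\ref{eqiso}) is due to Gabber and Loeser \cite{GL}.
Over the complex numbers, lower bounds for Euler characteristics follow
from the index formulas of Franecki and Kapranov \cite{FK} and of Wu and
Zhou \cite{WZ}; see \cite{AMP}. There, a sheaf has no wild ramification
at infinity to be controlled. For the constant sheaf on a curve,
(\ref{eqiso}) is a logarithmic form of algebraic hyperbolicity \cite{Dem}.
The estimate (\ref{eqbetti}) may be compared with Gromov's vanishing
theorem \cite{Gr}.

The difficulty in (\ref{eqiso}) is that the hyperplanes are chosen before
the sheaf. Each of them may be in special position with respect to the
characteristic cycle, so no theorem of Bertini type applies. We measure
the failure of general position by the multiplicity of a Chow form. The
degree of this form is proportional to the quantity we want to bound,
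and a polynomial cannot have large multiplicity at most points of a grid
\cite{DKSS}. Hence the average loss is a small fraction of the whole.
We use the characteristic cycles of Beilinson and Saito \cite{Be},
\cite{Sa} and the bilinear estimate of \cite{QST}.

The results have definite limits. They are inequalities on small open
subsets, and they do not settle the conjectures formulated in \cite{KS}.
They give independence of $\ell$ of Betti numbers only up to a relative
error $O(\e)$ (Corollary \ref{corell}), which falls short of the
conjectured exact independence. We do not know whether the bound on the
rank in Theorem \ref{thmtame} is necessary.

Section 1 contains the estimate on Chow forms. In Section 2, we turn it
into a lower bound for the Euler characteristics on a finite family of
tori. In Section 3, we prove (\ref{eqiso})--(\ref{eqcomp}). Section 4 is
devoted to the two applications.

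\tableofcontents

\bigskip
\noindent{\Large\bf Notation}

\medskip
The field $k$ is algebraically closed of characteristic $p\ge0$ and
$\ell\neq p$ is a prime number. Outside \S4.1, schemes are separated and
of finite type over $k$. The coefficient field $\Lambda$ is a finite field
of characteristic $\ell$ or $\Ql$. Complexes are bounded and constructible,
and functors are derived. We put $\PP=\PP^N$, where $N\ge1$.

For a complex $K$ on $\PP$ and a general linear subspace $L_a$ of
codimension $a$, we put
$$e_a(K)=(-1)^a\chi(L_a,K),\qquad
c(K)=\max_{0\le a\le N}\sum_i\dim H^i(L_a,K).$$
We have $e_a(K)=0$ for $a>N$. By constructibility, the geometric generic
linear subspace gives the same numbers. For a complex on a subscheme of
$\PP$, the same symbols refer to its extension by zero.

\section{Degrees of linear projections}

In \S1.1, we bound the drop of the degree of a linear projection by a
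multiplicity. In \S1.2, we average this bound over a finite family of
projections of the incidence variety.

\subsection{Multiplicities of Chow forms}

Let $Y$ be an integral closed subscheme of dimension $n$ and degree
$\delta$ of a projective space. Its Chow form $R_Y(u_0,\ldots,u_n)$ is a
polynomial in $n+1$ linear forms, homogeneous of degree $\delta$ in each
(\cite{Ko} I.3). It vanishes if and only if the $u_i$ have a common zero
on $Y$. An invertible linear substitution among the $u_i$ multiplies it by
a non-zero constant. If $u_1,\ldots,u_n$, with coefficients in an
algebraically closed extension of $k$, cut $Y$ properly in a 0-cycle
$\sum_{a=1}^\delta[y_a]$, we have
\begin{equation}
R_Y(w,u_1,\ldots,u_n)=\lambda\prod_{a=1}^\delta w(y_a)
\label{eqchow}
\end{equation}
with $\lambda$ independent of $w$.

For $u=(u_0,\ldots,u_n)$, let $\deg(u|Y)$ be the degree of the rational map
$Y\dashrightarrow\PP^n$ defined by $u$. It is $0$ if the map is not dominant
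or is nowhere defined. We extend $\deg(u|Y)$ additively and $R_Y$
multiplicatively to effective $n$-cycles.

\begin{lm}\label{lmchow}
For an effective $n$-cycle $Y$ of degree $\delta$ and every $u$, we have
$$0\le\delta-\deg(u|Y)\le{\rm mult}_uR_Y.$$
\end{lm}

\pf
We may assume $Y$ is integral. We put $\gamma=\deg(u|Y)$. Let
$Y^\circ\subset Y$ be the open subscheme where some $u_i$ is non-zero and
let $\Gamma\subset Y\times\PP^n$ be the closure of the graph of
$Y^\circ\to\PP^n$. Over a dense open subscheme of $\PP^n$, the scheme
$\Gamma$ is finite flat of degree $\gamma$ and is contained in
$Y^\circ\times\PP^n$. After a linear substitution among the $u_i$, we may
assume this open subscheme contains $o=(1:0:\cdots:0)$. Let
$\Phi\subset Y^\circ$ be the fiber over $o$. It has length $\gamma$. At its
points, $Y$ is Cohen-Macaulay and $u_1/u_0,\ldots,u_n/u_0$ is a regular
sequence.

Let $v=(v_0,\ldots,v_n)$ be general. Then ${\rm mult}_uR_Y$ is the order in
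$t$ of $R_Y(u+tv)$. Let $O$ be the valuation ring of an algebraic closure
of $k((t))$. Over this field, the forms $u_i+tv_i$ for $1\le i\le n$ cut $Y$
properly in a 0-cycle $\sum_{a=1}^\delta[y_a]$. We take coordinates of each
$y_a$ generating the unit ideal of $O$. By Gauss's lemma, the constant
$\lambda$ in (\ref{eqchow}) is then in $O$.

The subscheme of $Y\times{\rm Spec}\,k[[t]]$ defined by these $n$ forms is
quasi-finite and flat over $k[[t]]$ along $\Phi$. Hence exactly $\gamma$ of
the $y_a$, counted with multiplicities, specialize into $\Phi$. In
particular, $\gamma\le\delta$.

Suppose $u_0(y_a)\notin tO$. Since $u_i(y_a)=-tv_i(y_a)\in tO$ for $i\ge1$,
the image of $y_a$ in $\PP^n$ specializes to $o$. By the properness of
$\Gamma$, the point $y_a$ specializes into $\Phi$. Thus we have
$(u_0+tv_0)(y_a)\in tO$ for at least $\delta-\gamma$ indices $a$. By
(\ref{eqchow}), $R_Y(u+tv)$ is divisible by $t^{\delta-\gamma}$.
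\qed

We recall the Schwartz-Zippel lemma with multiplicities.

\begin{lm}\label{lmSZ}{\rm (\cite{DKSS})}
For a non-zero polynomial $f\in k[X_1,\ldots,X_n]$ and a subset
$S\subset k$ with $s$ elements, we have
$$\sum_{x\in S^n}{\rm mult}_xf\le\deg f\cdot s^{n-1}.$$
\end{lm}

\subsection{Gauss degrees}

Let $Q=\{(x,\xi)\mid\xi(x)=0\}\subset\PP\times\PP^\vee$ be the incidence
variety. It has dimension $2N-1$ and is homogeneous under $GL_{N+1}$. We
identify it with the bundle of lines in $T^*\PP$. Let $h$ and $h^\vee$ be
the hyperplane classes of the two factors. The line bundle $O(1)$ of this
projective bundle has class $h+h^\vee$ and defines the Segre embedding.
Degrees of cycles on $Q$ are taken with respect to this embedding.

For a square matrix $g$ of size $N+1$, let $g_0,\ldots,g_N$ be its rows,
regarded as linear forms, and let $g^0,\ldots,g^N$ be the columns of its
adjugate. We define linear forms on the Segre space by
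$$u_i(g)(x,\xi)=g_i(x)\,\xi(g^i)\qquad(0\le i\le N).$$
Their coefficients have degree $N+1$ in $g$. Their sum is
$\det g\cdot\xi(x)$ and vanishes on $Q$. We put
$u(g)=(u_1(g),\ldots,u_N(g))$.

\begin{df}\label{dfgauss}
For $g\in GL_{N+1}(k)$, let $T_g\subset\PP$ be the torus defined by
$g_0\cdots g_N\ne0$. For an effective $(N-1)$-cycle $Y$ on $Q$, we call
$\gamma_g(Y)=\deg(u(g)|Y)$ the Gauss degree of $Y$ with respect to $T_g$.
\end{df}

The cotangent bundle of $T_g$ is trivialized by the invariant forms
$\sum_it_i\,d\log g_i$ with $\sum_it_i=0$. At $x$, such a form is the
covector $\xi=\sum_it_ig_i/g_i(x)$, and $u_i(g)(x,\xi)=t_i\det g$. Hence,
over $T_g$, the map $u(g)$ is the projection
$T_g\times\PP^{N-1}\to\PP^{N-1}$ given by this trivialization. A component
of $Y$ lying over a hyperplane $g_i=0$ satisfies $u_i(g)=0$ and has Gauss
degree $0$. Thus $\gamma_g(Y)$ depends only on the restriction of $Y$ over
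$T_g$.

For a subset $S\subset k$ with $s>N+1$ elements, let $G_S$ be the set of
invertible matrices with entries in $S$ and put
\begin{equation}
\theta=\frac{N(N+1)}{s-N-1}.
\label{eqtheta}
\end{equation}

\begin{pr}\label{prav}
The set $G_S$ is not empty. For every effective $(N-1)$-cycle $Y$ of degree
$\delta$ on $Q$, we have
$$\frac1{|G_S|}\sum_{g\in G_S}\gamma_g(Y)\ge(1-\theta)\,\delta.$$
\end{pr}

\pf
We put $n=(N+1)^2$. Lemma \ref{lmSZ} applied to the determinant gives
$|G_S|\ge(s-N-1)s^{n-1}$.

We consider the polynomial $f(g)=R_Y(u(g))$ of degree $N(N+1)\delta$ in the
$n$ entries of $g$. We show $f\ne0$. The common zero locus $Z\subset Q$ of
the $u_i(1)$ is defined by $x_i\xi_i=0$ for $0\le i\le N$. It is the union
of the projectivized conormal bundles of the coordinate subspaces and has
dimension $N-1$. For invertible $g$, the common zero locus of the $u_i(g)$
is $g^{-1}Z$. Since $Q$ is homogeneous and $2(N-1)<\dim Q$, a general
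translate of $Z$ does not meet $Y$. Hence $f\ne0$.

By Lemma \ref{lmchow}, we have
$\delta-\gamma_g(Y)\le{\rm mult}_{u(g)}R_Y\le{\rm mult}_gf$. By Lemma
\ref{lmSZ}, we obtain
$$\sum_{g\in G_S}(\delta-\gamma_g(Y))\le N(N+1)\,\delta\,s^{n-1}
\le\theta\,\delta\,|G_S|.$$
\qed

\section{Euler characteristics on tori}

We recall the facts on characteristic cycles and on the complexity in
\S2.1. In \S2.2, we compare the Gauss degree with the Euler characteristic.

A perverse $\Ql$-sheaf has a torsion-free perverse integral model. Its
reduction is perverse and has the same Euler characteristic after any
pull-back. Hence statements on Euler characteristics of perverse sheaves
are reduced to the case where $\Lambda$ is finite.

\subsection{Characteristic cycles and complexity}

Assume $\Lambda$ is finite. For a complex $K$ on a smooth scheme $X$ of
dimension $n$, the singular support $SS\,K\subset T^*X$ is a closed conical
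subset of pure dimension $n$ \cite{Be}. The characteristic cycle $CC\,K$ is
an $n$-cycle supported on it. We use the following results of \cite{Sa}.

(a) If $K$ is perverse, $CC\,K$ is effective (Proposition 5.14).

(b) The formation of $CC\,K$ commutes with \'etale pull-back. Let
$L\subset X$ be a smooth closed subscheme of codimension $a$. Assume that
$SS\,K|_L$ has dimension at most $n-a$ and meets the conormal bundle only
in the zero section. Then $CC(K|_L[-a])$ is the push-forward of $CC\,K|_L$
by $T^*X|_L\to T^*L$ (Theorem 7.6).

(c) If $X$ is projective, $\chi(X,K)$ is the intersection number of $CC\,K$
with the zero section (Theorem 7.13).

For a perverse sheaf $K$ on $\PP$, let $Y(K)$ be the effective
$(N-1)$-cycle on $Q$ obtained from $CC\,K$ by discarding the zero section
and projectivizing the other components.

For arbitrary $\Lambda$ and a complex $K$ on $\PP$, we put
$$\kappa_a(K)=e_a(K)+2e_{a+1}(K)+e_{a+2}(K)\qquad(0\le a\le N-1)$$
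and
\begin{equation}
\delta(K)=\sum_{a=0}^N\binom{N+1}ae_a(K)
=\sum_{a=0}^{N-1}\binom{N-1}a\kappa_a(K).
\label{eqdelta}
\end{equation}
By inclusion and exclusion, we have
\begin{equation}
\delta(K)=\chi_c(T_g,K)\quad\text{for general }g.
\label{eqgen}
\end{equation}

\begin{lm}\label{lmdeg}
Let $K$ be a perverse sheaf on $\PP$.

1. If $\Lambda$ is finite, the degree of $Y(K)$ is $\delta(K)$.

2. We have $\kappa_a(K)\ge0$ for $0\le a\le N-1$.
\end{lm}

\pf
We may assume $\Lambda$ is finite. A general linear subspace $L$ of
codimension $a$ satisfies the condition in (b), by the dimension count on
$Q$ in the proof of Proposition \ref{prav}. The map $T^*\PP|_L\to T^*L$
induces a finite morphism on the projective completion of $SS\,K|_L$,
compatible with $O(1)$. Hence the Segre class of $CC(K|_L[-a])$ is the
restriction to $L$ of the Segre class $s(CC\,K)$. Since
$c(\Omega^1_L)=(1-h)^{N+1-a}$, we obtain
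$$e_a(K)=\deg\bigl(h^a(1-h)^{N+1-a}\cap s(CC\,K)\bigr)$$
from (c) and \cite{Fu} Proposition 6.1. If $r$ denotes the multiplicity of
the zero section, this means
$$e_a(K)=(-1)^{N-a}(N+1-a)\,r+
\int_{Y(K)}\frac{h^a(1-h)^{N+1-a}}{1-h-h^\vee}.$$
This also holds for $a=N+1$. In $\kappa_a(K)$, the terms in $r$ cancel and
we get
$$\kappa_a(K)=\int_{Y(K)}h^a\sum_{j\ge0}(h^\vee)^j(1-h)^{N-2-a-j}
=\int_{Y(K)}h^a(h^\vee)^{N-1-a}.$$
The right hand side is non-negative by (a). Substituting it in
(\ref{eqdelta}), we obtain $\delta(K)=\int_{Y(K)}(h+h^\vee)^{N-1}$.
\qed

We also use the following theorem (\cite{QST} Theorem 5.1).

(d) There is a constant $C_N$ depending only on $N$ such that, for all
$\Ql$-complexes $A$ and $B$ on $\PP$, we have
$$\sum_i\dim H^i(\PP,A\otimes B)\le C_N\,c(A)\,c(B).$$

\subsection{A lower bound on a finite family of tori}

In characteristic $0$, the Euler characteristic of a perverse sheaf on a
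torus equals the Gauss degree \cite{FK}. In characteristic $p$, this fails
already for an Artin-Schreier sheaf on ${\mathbb G}_m$. We need only an
inequality. We obtain it by pulling back by multiplication maps, as is done
for abelian varieties in \cite{RS}.

\begin{lm}\label{lmgauss}
Assume $\Lambda$ is finite. For a perverse sheaf $K$ on $\PP$ and
$g\in GL_{N+1}(k)$, we have $0\le\gamma_g(Y(K))\le\chi_c(T_g,K)$.
\end{lm}

\pf
We may assume $g=1$. Both sides depend only on the restriction of $K$ to
$T=T_1$, so we may assume $K$ is the extension by zero of this restriction.
Let $m$ be a power of $\ell$ and $f:\PP\to\PP$ be the $m$-th power map on
the coordinates. On $T$, it is an \'etale covering of degree $m^N$. Hence
$f^*K$ is perverse. Since $f$ multiplies the invariant forms by $m$, we have
$\gamma_1(Y(f^*K))=m^N\gamma_1(Y(K))$. By Lemmas \ref{lmchow} and
\ref{lmdeg}.1, we obtain
\begin{equation}
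m^N\gamma_1(Y(K))\le\delta(f^*K)=\sum_{a=0}^N\binom{N+1}ae_a(f^*K).
\label{eqm}
\end{equation}
The Galois group of $f$ is an $\ell$-group, so that $f_*\Lambda$ is a
successive extension of $m^N$ constant sheaves of rank 1 on $T$. Thus
$e_0(f^*K)=m^N\chi_c(T,K)$. It suffices to show
$e_a(f^*K)=O(m^{N-a})$ and to let $m\to\infty$ in (\ref{eqm}).

We stratify $\PP$ and lift modular representations of finite groups to
virtual representations in characteristic $0$ (\cite{Se} \S16.1). This gives
a virtual constructible $\Ql$-sheaf having the same Euler characteristic as
$K$ after any pull-back. Hence it suffices to prove the estimate for a fixed
$\Ql$-complex $A$ in place of $K$.

Let $L$ be a general linear subspace of codimension $a$ and put
$B=(f|_L)_*\Ql$. We have $\chi(L,f^*A)=\chi(\PP,A\otimes B)$. By (d), it
suffices to show $c(B)=O(m^{N-a})$. For a general linear subspace $M$, we
have $H^*(M,B)=H^*(L\cap f^{-1}(M),\Ql)$. The scheme $f^{-1}(M)$ is smooth,
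because $M$ is transversal to the torus orbits and $f$ is \'etale on each
orbit. By Bertini's theorem, for a general pair $(L,M)$, the intersection
$L\cap f^{-1}(M)$ is empty or is a smooth complete intersection of
hypersurfaces of degree $m$ in $\PP^{N-a}$. Its Euler characteristic is a
polynomial in $m$ of degree at most $N-a$, and its Betti numbers outside the
middle degree are at most $1$. The estimate follows.
\qed

\begin{thm}\label{thmav}
Let $S\subset k$ be a finite set with $s>N+1$ elements. For every perverse
sheaf $K$ on $\PP$, we have
$$\frac1{|G_S|}\sum_{g\in G_S}\chi_c(T_g,K)\ge(1-\theta)\,\delta(K).$$
\end{thm}

\pf
We may assume $\Lambda$ is finite. We apply Proposition \ref{prav} to $Y(K)$
and use Lemmas \ref{lmdeg}.1 and \ref{lmgauss}.
\qed

By (\ref{eqgen}), the theorem says that a fixed finite family of tori is on
average almost as good as a general torus, for all perverse sheaves at once.

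\section{The isoperimetric inequality}

We prove (\ref{eqiso}) in \S3.1 and derive the bounds on Betti numbers and on
ramification in \S3.2. Recall that $f_!$ preserves perversity for an affine
quasi-finite morphism $f$ (\cite{BBD} 4.1.3). In particular, the extension by
zero of a perverse sheaf on an affine subscheme of $\PP$ is perverse. Recall
also that, for a perverse sheaf $K$ on $\PP$ and a general hyperplane
$i:H\to\PP$, the complex $i^*K[-1]$ is perverse and
$i^!K\simeq i^*K(-1)[-2]$.

\subsection{Small affine schemes}

\begin{df}\label{dfsmall}
Let $\e>0$. We say an affine scheme $U$ over $k$ is $\e$-small if it is given
as a locally closed subscheme of $\Omega_S\subset\PP^N$, for some $N\ge1$ and
some finite set $S\subset k$ with $|S|\ge(N+1)^2+N/\e$.
\end{df}

An affine subscheme of an $\e$-small scheme is $\e$-small.

\begin{lm}\label{lmsmall}
Let $F$ be a perfect field with algebraic closure $k$, let $X$ be a
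quasi-projective scheme over $F$ and let $\e>0$. Every finite subset of $X$
has an affine open neighborhood $U$ such that $U_k$ is $\e$-small.
\end{lm}

\pf
We take an immersion $X_k\to\PP^N$ and a sufficiently large $S$. After a
general projective transformation, the finitely many points of $X_k$ above
the given subset lie in $\Omega_S$. The intersection of the finitely many
Galois conjugates of $X_k\cap\Omega_S$ descends to an open neighborhood of
the subset in $X$. It contains an affine one.
\qed

\begin{thm}\label{thmiso}
Let $U$ be $\e$-small and $P$ be a perverse sheaf on $U$. For every $a\ge0$,
we have
$$0\le e_{a+1}(P)\le\e\cdot e_a(P).$$
In particular, $0\le e_a(P)\le\e^a\chi_c(U,P)$.
\end{thm}

\pf
Let $K$ be the extension of $P$ by zero to $\PP$ and write $e_a=e_a(K)$. For
every $g\in G_S$, the torus $T_g$ contains $\Omega_S$. Hence
\begin{equation}
\chi_c(T_g,K)=\chi_c(U,P)=e_0.
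\label{eqall}
\end{equation}
By Lemma \ref{lmgauss}, we have $e_0\ge0$. For a general linear subspace $L$
of codimension $a$, the complex $P_a=P|_{U\cap L}[-a]$ is a perverse sheaf on
the $\e$-small scheme $U\cap L$, and $e_i(P_a)=e_{a+i}$. Thus $e_a\ge0$ for
every $a$, and it suffices to prove $e_1\le\e\,e_0$.

Since $s=|S|>(N+1)^2$, we have $\theta<1$. By Theorem \ref{thmav},
(\ref{eqall}) and (\ref{eqdelta}), we obtain
$$e_0\ge(1-\theta)\,\delta(K)\ge(1-\theta)\bigl(e_0+(N+1)e_1\bigr).$$
Therefore
$$e_1\le\frac\theta{(N+1)(1-\theta)}\,e_0=\frac N{s-(N+1)^2}\,e_0\le\e\,e_0.$$
\qed

\begin{rmk}\label{rmkex}\rm
1. Let $S={\mathbb F}_q$, $U=\Omega_S$ and $P=\Lambda[N]$. Inclusion and
exclusion over the rational linear subspaces give
$e_0=\prod_{i=1}^N(q^i-1)$ and $e_0+e_1=\prod_{i=1}^Nq^i$. Hence
$e_1/e_0\ge1/(q-1)$, and (\ref{eqeps}) is optimal up to the factor $N$ as
$q\to\infty$.

2. Assume $p>0$ and let $U=(\PP^1\setminus\{0,1,\infty\})^2$. Let
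${\cal L}_n$ be the Artin-Schreier sheaf defined by $xy^{p^n}$. It is the
pull-back of ${\cal L}_0$ by a universal homeomorphism, so
$\chi_c(U,{\cal L}_n)$ is independent of $n$. For $n\ge1$, the Swan conductor
of ${\cal L}_n$ on a general line of the $(x,y)$-plane is $p^n+1$. Thus
neither Theorem \ref{thmiso}, with any constant, nor Theorem \ref{thmN} below
holds on $U$.

3. We may take $S=\{0,1,\ldots,s-1\}$ whenever $p=0$ or $p\ge s$. Hence a
single open subscheme of $\PP^N_{\mathbb Z}$ works for almost all $p$, with
the same $\e$.
\end{rmk}

\subsection{Betti numbers and ramification}

\begin{lm}\label{lmWL}
Let $P$ be a perverse sheaf on an affine subscheme $U$ of $\PP$. Then
$H^i_c(U,P)=0$ for $i<0$, and $\dim H^i_c(U,P)\le e_i(P)+e_{i+1}(P)$ for
$i\ge0$.
\end{lm}

\pf
The vanishing is Artin's theorem. Let $K$ be the extension by zero, $H$ be a
general hyperplane and $P_1=P|_{U\cap H}[-1]$. We write $h^i$ for the
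dimension of $H^i_c$. Since $\PP\setminus H$ is affine, we have
$H^i(\PP\setminus H,K)=0$ for $i>0$. The Gysin sequence then gives
$h^1(P)\le h^0(P_1)$ and $h^i(P)=h^{i-1}(P_1)$ for $i\ge2$. Hence
$$e_0(P)+e_1(P)=h^0(P)-h^1(P)+h^0(P_1)\ge h^0(P).$$
This is the case $i=0$. The general case follows from
$h^i(P)\le h^{i-1}(P_1)$ by induction on $i$.
\qed

\begin{thm}\label{thmbetti}
Let $\e<1$, let $U$ be $\e$-small and $P$ be a perverse sheaf on $U$. We put
$\chi=\chi_c(U,P)$.

1. For $i\ge0$, we have $\dim H^i_c(U,P)\le(1+\e)\,\e^i\chi$.

2. We have $\chi\le c(P)\le\frac{1+\e}{1-\e}\,\chi$.

3. The length of $P$ is at most $\chi$.

4. If $\Lambda=\Ql$, then for every complex $A$ on $\PP$, we have
$$\sum_i\dim H^i_c(U,P\otimes A)\le C_N\,\frac{1+\e}{1-\e}\,c(A)\,\chi.$$
In particular, the total dimension of every stalk of $P$ is at most
$C_N\frac{1+\e}{1-\e}\chi$.
\end{thm}

\pf
1. This follows from Lemma \ref{lmWL} and Theorem \ref{thmiso}.

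2. The first inequality holds by the definition of $c(P)$. By 1, the sum of
the Betti numbers of $P_a$ is at most
$\frac{1+\e}{1-\e}e_a(P)\le\frac{1+\e}{1-\e}\chi$.

3. If $P\ne0$ has support of dimension $n$, then $P_n$ is a non-zero sheaf
with finite support and $e_n(P)>0$. Hence $\chi\ge1$ by Theorem
\ref{thmiso}. The assertion follows by additivity.

4. This follows from 2 and (d). For the stalks, we take for $A$ a skyscraper
sheaf of rank 1.
\qed

For smooth sheaves, we obtain the converse reading of (\ref{eqgos}).

\begin{cor}\label{corram}
Let $U$ be $\e$-small, smooth and connected of dimension $d\ge1$, and let
${\cal F}$ be a smooth sheaf on $U$. Let $\overline U$ be the closure in $\PP$
and $C$ be the intersection of $U$ with a general linear subspace of
codimension $d-1$. Then we have
$${\rm rank}\,{\cal F}\cdot\deg\overline U\le\e^d\,|\chi_c(U,{\cal F})|,\qquad
\deg{\rm Sw}({\cal F}|_C)\le\e^{d-1}|\chi_c(U,{\cal F})|.$$
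\end{cor}

\pf
We apply Theorem \ref{thmiso} to $P={\cal F}[d]$. We have
$e_d(P)={\rm rank}\,{\cal F}\cdot\deg\overline U$. The
Grothendieck-Ogg-Shafarevich formula gives
\begin{equation}
e_{d-1}({\cal F}[d])={\rm rank}\,{\cal F}\cdot e_{d-1}(\Lambda_U[d])
+\deg{\rm Sw}({\cal F}|_C),
\label{eqcurve}
\end{equation}
and $e_{d-1}(\Lambda_U[d])\ge0$.
\qed

\begin{cor}\label{corell}
Let $\e<1$ and let $U$ be $\e$-small. Let $V$ be a smooth affine scheme purely
of dimension $n$ admitting a quasi-finite morphism $f:V\to U$. Then, for every
$\ell\ne p$ and for $\Lambda={\mathbb F}_\ell$ or $\Ql$, we have
$$\sum_{i\ne n}\dim H^i_c(V,\Lambda)\le\frac{\e(1+\e)}{1-\e}\,|\chi_c(V)|.$$
The same bound holds for $\bigl|\dim H^n_c(V,\Lambda)-|\chi_c(V)|\bigr|$.
\end{cor}

\pf
We apply Theorem \ref{thmbetti}.1 to the perverse sheaf $f_!\Lambda[n]$.
\qed

Here $\chi_c(V)$ is independent of $\ell$ and of $\Lambda$.

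\section{Finiteness and tameness}

We prove the Hermite-Minkowski theorem in \S4.1 and the numerical criterion
for tameness in \S4.2.

\subsection{A Hermite-Minkowski theorem}

In this subsection, $F$ is a finite field with algebraic closure $k$ and
$\Lambda=\Ql$. Let $U$ be an affine scheme of finite type over $F$ such that
$U_k$ is $\frac12$-small. By Lemma \ref{lmsmall}, every scheme of finite type
over $F$ is covered by such open subschemes. A twist means the tensor product
with a character of ${\rm Gal}(k/F)$. We fix an isomorphism
$\Ql\simeq{\mathbb C}$. We use the following two results.

(e) An irreducible smooth Weil sheaf on a smooth connected scheme over a finite
field becomes an \'etale sheaf pure of weight $0$ after multiplying the
Frobenius by a scalar (\cite{De} 1.3.4, \cite{La} VII.6; see \cite{EK} \S4).

(f) Let $A$ and $A'$ be geometrically simple perverse sheaves on
${\mathbf A}^N$ over a finite field $F'$, pure of weight $0$. Let $t_A$ and
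$t_{A'}$ be their trace functions on $F'^N$. Then
$$\sum_x|t_A(x)|^2=1+O\bigl(c(A)^2|F'|^{-1/2}\bigr).$$
If $A$ and $A'$ are not geometrically isomorphic, then
$$\sum_xt_A(x)\overline{t_{A'}(x)}=O\bigl(c(A)c(A')|F'|^{-1/2}\bigr).$$
The implied constants depend only on $N$ (\cite{QST} Theorem 1.2).

The passage from (f) to finiteness in the next proof follows \cite{QST} \S7.

\begin{lm}\label{lmSigma}
Let $B\ge1$ be an integer. Let $\Sigma_B$ be the set of isomorphism classes of
simple constituents of $P|_{U_k}$, where $P$ runs through the perverse sheaves
on $U$ with $\chi_c(U_k,P)\le B$. Then $\Sigma_B$ is finite.
\end{lm}

\pf
By Theorem \ref{thmbetti}.3, each such $P|_{U_k}$ has length at most $B$. Hence
every $E\in\Sigma_B$ is fixed by the $B!$-th power of the Frobenius. It also
satisfies $\chi_c(U_k,E)\le B$. We have an immersion
$U_k\to\Omega_S\subset{\mathbf A}^N$, where ${\mathbf A}^N$ is the complement of
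one of the hyperplanes. Let $F'$ be a finite extension of $F$, of degree
divisible by $B!$, over which it is defined. By (e) and the purity of
intermediate extensions (\cite{BBD} 5.3.2), the intermediate extension $A_E$ of
$E$ to ${\mathbf A}^N$ descends to a perverse sheaf over $F'$ pure of weight
$0$.

We bound $c(A_E)$. After extension by zero to $\PP$, the perverse sheaf $A_E$ is
a quotient of $E$. The functions $\kappa_0,\ldots,\kappa_{N-1}$ and $e_N$ are
additive, and they are non-negative on perverse sheaves by Lemma \ref{lmdeg}.2.
Hence their values at $A_E$ are at most those at $E$, which are at most $4B$ by
Theorem \ref{thmiso}. By descending induction on $a$, we get $e_a(A_E)=O(B)$.
Lemma \ref{lmWL}, applied to ${\mathbf A}^N$ and to its linear sections, gives
$c(A_E)=O(B)$. The implied constants depend only on $N$.

We enlarge $F'$ so that the error terms in (f) are at most $\frac14$ for all the
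$A_E$. Then the functions $t_{A_E}$ satisfy $\|t_{A_E}\|^2\le\frac54$, and
$\|t_{A_E}-t_{A_{E'}}\|^2\ge1$ for $E\ne E'$. Since they lie in a hermitian space
of finite dimension, they are finite in number.
\qed

\begin{thm}\label{thmN}
For every $B$, there are only finitely many simple perverse sheaves $P$ on $U$
with $\chi_c(U_k,P)\le B$, up to isomorphism and twist. In particular, if $U$ is
smooth and connected, there are only finitely many irreducible smooth sheaves
${\cal F}$ on $U$ with $|\chi_c(U_k,{\cal F})|\le B$, up to isomorphism and twist.
\end{thm}

\pf
The pull-back of a simple perverse sheaf to $U_k$ is semi-simple. Suppose the
pull-backs of two simple perverse sheaves $P$ and $P'$ have a common constituent.
Then the Frobenius has an eigenvector in ${\rm Hom}(P|_{U_k},P'|_{U_k})$. It
defines an isomorphism from a twist of $P$ to $P'$. Thus the assertion follows
from Lemma \ref{lmSigma}.
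\qed

\begin{thm}\label{thmH}
For every $B$, there are only finitely many isomorphism classes of $U$-schemes
$f:V\to U$ satisfying the following conditions.

{\rm (i)} $V$ is affine, connected and smooth over $F$.

{\rm (ii)} $f$ is quasi-finite and generically unramified.

{\rm (iii)} $|\chi_c(V_k)|\le B$.

\noindent
In particular, if $U$ is smooth, it has only finitely many connected finite
\'etale coverings with a given Euler characteristic.
\end{thm}

\pf
We put $n=\dim V$. Then $P=f_!\Ql[n]$ is perverse and
$\chi_c(U_k,P)=|\chi_c(V_k)|\le B$. Let $Z\subset U$ be the closure of $f(V)$.
Each irreducible component of $Z_k$ is the support of an element of $\Sigma_B$.
By Lemma \ref{lmSigma}, we may fix $Z$.

Let $G$ be the absolute Galois group of the function field $F(Z)$ and
$G^0$ be the kernel of $G\to{\rm Gal}(k/F)$. By (ii), the extension $F(V)$ of
$F(Z)$ is finite separable. The generic stalk of $P[-n]$ is the corresponding
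permutation representation of $G$. Its restriction to $G^0$ is a direct sum of at
most $B$ irreducible representations with finite image, taken from a finite list
determined by $\Sigma_B$. Hence the degree $[F(V):F(Z)]$ is bounded, and the
representation is trivial on an open subgroup $G^1$ of $G^0$ independent of $V$.
Since the list is stable under conjugation by $G$, we may take $G^1$ normal in
$G$. The quotient $G/G^1$ is an extension of $\widehat{\mathbb Z}$ by a finite
group, and has only finitely many open subgroups of bounded index. Thus we may fix
$F(V)$.

Let $\overline V$ be the normalization of $Z$ in $F(V)$. By Zariski's main
theorem, $V$ is an open subscheme of $\overline V$. Since $V$ is affine, the
complement $W$ is purely of codimension $1$. The kernel of the map from the
extension by zero of $\Ql[n]$ to its intermediate extension on $\overline V$ has
support $W$. The direct image by the finite map $\overline V\to U$ is exact. Hence
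each irreducible component of $W_k$ maps onto the support of an element of
$\Sigma_B$. Only finitely many prime divisors of $\overline V_k$ have this
property. Thus there are finitely many possibilities for $W$, and so for $V$.
\qed

\subsection{A converse to Deligne's theorem}

We return to an arbitrary algebraically closed field $k$. A finite set of curves
does not detect tameness. For example, if $p>0$ and a non-zero polynomial
$\varphi(x,y)$ vanishes on given curves in ${\mathbf A}^2$, the Artin-Schreier
sheaf of $x\varphi^p$ is trivial on them and is wildly ramified at infinity. For
sheaves of bounded rank, a finite set of open subsets does detect it.

\begin{thm}\label{thmtame}
Let $X$ be a smooth connected projective scheme of dimension $d\ge1$, let $D$ be a
divisor with simple normal crossings and put $U=X\setminus D$. Let $r\ge1$ be an
integer. Then there exist dense affine open subschemes $U_1,\ldots,U_n$ of $U$ such
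that, for every smooth sheaf ${\cal F}$ on $U$ of rank at most $r$, the following
conditions are equivalent.

{\rm (1)} ${\cal F}$ is tamely ramified along $D$.

{\rm (2)} $\chi_c(U_i,{\cal F})={\rm rank}\,{\cal F}\cdot\chi_c(U_i)$ for every $i$.

{\rm (3)} $\sum_{i=1}^n\deg{\rm Sw}({\cal F}|_{U_i})=0$.
\end{thm}

\pf
For any choice of the $U_i$, the implication (1)$\Rightarrow$(2) is Deligne's
theorem \cite{Il}. Indeed, by Abhyankar's lemma, the inertia groups at the points of
$X$ act on the reduction of ${\cal F}$ through groups of order prime to $p$. The
implication (2)$\Rightarrow$(3) follows from (\ref{eqgos}). We construct the $U_i$ so
that (3) implies (1).

We embed $X$ in a projective space. Since $U\to X$ is affine, the extension by zero
$K_0$ of $\Lambda_U[d]$ is perverse. The numbers $\kappa_a(K_0)$ do not change if we
embed the projective space linearly in a larger one. Hence we may assume $N>d$ and
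\begin{equation}
\binom{N-1}{d-1}>r\sum_{a=0}^{d-2}\binom{N-1}a\kappa_a(K_0).
\label{eqN}
\end{equation}
We take $S$ so large that $\theta\,(r\,\delta(K_0)+1)<1$. We move $X$ by a general
projective transformation. By (\ref{eqgen}), we then have
$\chi_c(T_g,K_0)=\delta(K_0)$ for every $g\in G_S$. We take for $U_1,\ldots,U_n$ the
dense affine open subschemes $U\cap T_g$ for $g\in G_S$.

Let ${\cal F}$ be a smooth sheaf of rank $\rho\le r$ that is not tamely ramified along
$D$, and let $K$ be the extension by zero of ${\cal F}[d]$. We may assume $\Lambda$ is
finite. The inertia group at the generic point of some component of $D$ acts through a
group of order divisible by $p$. This point is a closed point of the generic fiber of a
general linear projection $X\dashrightarrow\PP^{d-1}$. The image of the inertia group
does not change when we pass to the geometric generic fiber. Hence
$\deg{\rm Sw}({\cal F}|_C)\ge1$ for a general curve section $C$ of $U$.

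By (\ref{eqcurve}), we obtain $\kappa_{d-1}(K)\ge\rho\,\kappa_{d-1}(K_0)+1$. We also have
$\kappa_a(K)=\rho\,\kappa_a(K_0)$ for $a\ge d$, and $\kappa_a(K)\ge0$ for every $a$ by
Lemma \ref{lmdeg}.2. By (\ref{eqdelta}) and (\ref{eqN}), it follows that
$\delta(K)\ge\rho\,\delta(K_0)+1$. Theorem \ref{thmav} now gives
$$\frac1n\sum_{g\in G_S}\chi_c(T_g,K)\ge(1-\theta)\bigl(\rho\,\delta(K_0)+1\bigr)
>\rho\,\delta(K_0)=\frac\rho n\sum_{g\in G_S}\chi_c(T_g,K_0).$$
By (\ref{eqgos}), this means $(-1)^{d-1}\sum_i\deg{\rm Sw}({\cal F}|_{U_i})>0$. Thus (3)
does not hold.
\qed

\end{document}
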